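\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Real}{\operatorname{Re}}
\newcommand{\Imag}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\half}{\tfrac12}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\dd}{\,d}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Dc}{\mathcal D}

\title{Simple zeros of $L$-functions of degree greater than two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E$ be an elliptic curve over $\Q$. We prove unconditionally that, for all but boundedly many quadratic fields $K$, the degree four $L$-function of $E$ over $K$ has $\Omega(T\log T)$ simple zeros on the critical line up to height $T$. The same holds for the zeta functions of all but boundedly many non-normal cubic fields, for infinite families of quartic and sextic fields, and for products of every degree. The main tool is an inequality of large sieve type. It shows that only boundedly many $L$-functions of degree at most two can vanish on a given dense set of points.
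\end{abstract}

\maketitle

\section{Introduction and main results}

Let $E$ be an elliptic curve over $\Q$, let $K$ be a quadratic field, and let $L(s,E/K)$ be the Hasse--Weil $L$-function of $E$ over $K$. All $L$-functions are normalised to have critical line $\Real s=\half$. We write $N^*(T,F)$ for the number of \emph{simple} zeros $\half+i\gamma$ of a function $F$ with $0<\gamma\le T$.

The function $L(s,E/K)$ has degree four, and it has about $\frac2\pi T\log T$ zeros up to height $T$. Our main result finds a positive proportion of simple zeros among them.

\begin{theorem}\label{thm:main}
There are absolute constants $B$ and $c>0$ with the following property. For every elliptic curve $E$ over $\Q$, and all but at most $B$ quadratic fields $K$,
\[
  \limsup_{T\to\infty}\frac{N^*(T,L(\cdot,E/K))}{T\log T}\ \ge\ c .
\]
More precisely, given any finite set of quadratic fields, for each sufficiently large $T$ the inequality $N^*(T,L(\cdot,E/K))\ge cT\log T$ holds for all but at most $B$ of them.
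\end{theorem}

Some exception must be allowed. If $E$ has complex multiplication by $K$, then $L(s,E/K)$ is a square and has no simple zeros.

The function $L(s,E/K)$ is a product of two factors of degree two, and the problem is to keep the zeros of one factor away from the simple zeros of the other. We do this by a general non-vanishing theorem. Let $\Fc_1$ be the set of primitive non-principal Dirichlet characters. Let $\Fc_2$ consist of the primitive holomorphic cusp forms of all weights, levels and characters, together with the Maass newforms attached to even irreducible dihedral Galois representations. A set is \emph{well spaced at height $T$} if it lies in $[T/1000,T]$ and its points are at least $1/\log T$ apart.

\begin{theorem}\label{thm:nonvanishing}
There is an absolute constant $C$ with the following property. Let $d\in\{1,2\}$ and $0<\delta\le1$, and let $f_1,\dots,f_r$ be distinct members of $\Fc_d$, where $r\ge C/\delta$. Let $T$ be large in terms of $f_1,\dots,f_r$, and let $\Sc$ be any set, well spaced at height $T$, with $|\Sc|\ge\delta T\log T$. Then for some $j$
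\[
  \#\{t\in\Sc:L(\half+it,f_j)\ne0\}\ \ge\ C^{-1}\delta^2\,T\log T .
\]
\end{theorem}

The set $\Sc$ need have no arithmetic structure, and $C$ does not depend on the levels or weights.

\subsection{Background}
Simple zeros are well understood in degree one. Montgomery \cite{Montgomery} showed on the Riemann hypothesis that two thirds of the zeros of $\zeta(s)$ are simple. Alp\"oge and Furman \cite{AF} recently removed the hypothesis, and Lamzouri \cite{Lamzouri} found a second proof.

In degree two, Conrey and Ghosh \cite{CG} found infinitely many simple zeros for Ramanujan's cusp form, and Booker \cite{Booker} did so for every holomorphic newform. After work of Booker, Milinovich and Ng \cite{BMN}, de Faveri \cite{deFaveri} obtained $\Omega(T^{2/27-\epsilon})$ simple zeros at arbitrary level. Pearce-Crump \cite{PC} raised the exponent to $\frac4{35}$ as an application of his sixth moment bound, and that paper is our starting point. On the generalised Riemann hypothesis, Milinovich and Ng \cite{MN} obtained $\gg T(\log T)^{-\epsilon}$ simple zeros.

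The closest earlier work on products is that of Conrey, Ghosh and Gonek \cite{CGG}. They proved that the zeta function of a quadratic field has $\gg T^{6/11}$ simple zeros, by evaluating sums of one factor over the zeros of the other. We know of no published result giving infinitely many simple zeros for an elliptic curve over a field other than $\Q$, or for a number field of degree greater than two.

Theorem \ref{thm:nonvanishing} evaluates no sum over zeros. It combines three familiar ideas: the statistical independence of distinct $L$-functions, used by Bombieri and Hejhal \cite{BH} and by Bombieri and Perelli \cite{BP}; mollification at a prescribed set of points, as in Li and Radziwi\l\l\ \cite{LR}; and the Hal\'asz--Montgomery principle that one vector cannot correlate with many almost orthogonal vectors.

\subsection{Applications}
Two further consequences are proved in Section \ref{sec:applications}.

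\subsubsection{Number fields.}
Fields are counted up to isomorphism.

\begin{theorem}\label{thm:fields}
There are absolute constants $B$ and $c>0$ such that
\begin{equation}\label{eq:fields}
  \limsup_{T\to\infty}\frac{N^*(T,\zeta_K)}{T\log T}\ \ge\ c
\end{equation}
in the following cases.
\begin{enumerate}
\item[(a)] The inequality holds for all but at most $B$ non-normal cubic fields $K$.
\item[(b)] Let $k$ be a quadratic field, outside a set of at most $B$ fields. Then it holds for all but at most $B$ non-normal quartic fields $K\supset k$, and for all but at most $B$ normal sextic fields $K\supset k$ with Galois group $S_3$.
\end{enumerate}
\end{theorem}

All signatures are allowed. For each $k$, both families in (b) are infinite.

\subsubsection{Arbitrary degree.}

\begin{theorem}\label{thm:products}
For each $n\ge2$ there are constants $B_n$ and $c_n>0$ with the following property. Let $F$ be $\zeta(s)$, a primitive Dirichlet $L$-function, or the $L$-function of a primitive holomorphic cusp form with trivial character. Choose $f_2,\dots,f_n\in\Fc_1\cup\Fc_2$ in turn, each outside a certain set of at most $B_n$ elements determined by $F$ and the earlier choices. Then
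\[
  \limsup_{T\to\infty}\frac{N^*\bigl(T,F\,L(\cdot,f_2)\cdots L(\cdot,f_n)\bigr)}{T\log T}\ \ge\ c_n .
\]
\end{theorem}

In particular there are abelian varieties over $\Q$ of every dimension whose $L$-functions have $\Omega(T\log T)$ simple zeros on the critical line.

These results have three limitations. The exceptional sets are bounded in size but not identified. For an individual field we obtain an upper limit and not a lower limit. Finally, all our $L$-functions factor over $\Q$, and we prove nothing about primitive $L$-functions of degree three or more.

\subsection{Outline of the proof}
We write $\Lc=\log T$. Implied constants, and the rate of decay of $o(1)$, may depend on $\epsilon$ and on the $L$-functions involved, unless they are called absolute.

To each $f\in\Fc_d$ we attach a short mollifier $M_f$, and we put $U_f(s)=L(s,f)M_f(s)$. Sections \ref{sec:afe} and \ref{sec:mixed} establish two facts. The mean square of $U_f$ near the critical line is bounded by an \emph{absolute} constant, because the mollifier cancels the arithmetic factor. Moreover the functions $U_f-1$ are asymptotically orthogonal.

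The average of $r$ of the functions $U_f$ is therefore $1+O(r^{-1/2})$ in mean square. If $r$ is large compared with $1/\delta$, this average cannot vanish on most of $\Sc$. This gives Theorem \ref{thm:nonvanishing} in Section \ref{sec:discrete}.

For the applications, $\Sc$ is a set of simple zeros of the first factor, so we need $\gg T\Lc$ well-spaced simple zeros in degrees one and two. The published counts in degree two are too small, and Proposition \ref{prop:base} supplies what is needed. Section \ref{sec:odd} shows that the critical zeros found by Andersen and Thorner \cite{AT} may be taken to have odd order. Section \ref{sec:base} shows that not all of these can be multiple. That argument follows \cite{AF} and \cite{Lamzouri}, with a fourth moment added. Higher correlations were used to bound multiplicities, conditionally, in \cite{GLL}.

\section{The approximate functional equation}\label{sec:afe}

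We recall some standard facts about $f\in\Fc_d$; see \cite[Chapter 5]{IK}. Write
\[
  L(s,f)=\sum_{n\ge1}\lambda_f(n)n^{-s},\qquad L(s,f)^{-1}=\sum_{n\ge1}\mu_f(n)n^{-s}.
\]
Both $|\lambda_f(n)|$ and $|\mu_f(n)|$ are at most the number of divisors of $n$. The function $L(s,f)$ is entire and satisfies $L(s,f)=X_f(s)L(1-s,\bar f)$, where
\[
  X_f(s)=\epsilon_f\,q_f^{\frac12-s}\prod_{j=1}^d\frac{\Gamma_{\R}(1-s+\kappa_j)}{\Gamma_{\R}(s+\kappa_j)},\qquad |\epsilon_f|=1,\quad\kappa_j\ge0,
\]
and $\Gamma_\R(s)=\pi^{-s/2}\Gamma(s/2)$. Uniformly for $\half\le\sigma\le1$ and $V\ge1$,
\begin{equation}\label{eq:meansquare}
  \int_{-V}^V|L(\sigma+it,f)|^2\dd t\ll V^{1+\epsilon}.
\end{equation}

For $f,g\in\Fc_d$ and $\Real z>0$ put
\[
  Z_{f,g}(z)=\exp\Bigl(\sum_p\lambda_f(p)\overline{\lambda_g(p)}\,p^{-1-z}\Bigr).
\]
This is $L(1+z,f\times\bar g)$ times a function that is holomorphic and non-zero at $z=0$. The Rankin--Selberg $L$-function has a simple pole at $1$ if $f=g$, and is otherwise holomorphic and non-zero there. So, as $z\to0$,
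\begin{equation}\label{eq:orth}
  Z_{f,f}(z)\sim c_{f}\,z^{-1},\qquad Z_{f,g}(z)\to c_{f,g}\quad(f\ne g),
\end{equation}
with non-zero constants $c_f$ and $c_{f,g}$.

Our cutoffs are smooth on the logarithmic scale. Fix a smooth decreasing function $\phi$ with $\phi(x)=1$ for $x\le-1$ and $\phi(x)+\phi(-x)=1$. Then $\Phi(z)=-\int\phi'(x)e^{xz}\dd x$ is even and entire, decays rapidly in vertical strips, and has $\Phi(0)=1$. Put
\[
  Y=T^{1/100},\qquad\ell=\log Y .
\]
For $y>0$ we have
\begin{equation}\label{eq:mellin}
  \varphi(y):=\phi\Bigl(\frac{\log y}\ell\Bigr)=\frac1{2\pi i}\int_{(1/\ell)}y^{-z}\,\Phi(\ell z)\frac{dz}z .
\end{equation}
Thus $\varphi(y)=1$ for $y\le1/Y$, and $\varphi(y)=0$ for $y\ge Y$. Fix also a smooth function $0\le w\le1$, supported in $[10^{-4},3]$ and equal to $1$ on $[\frac1{2000},2]$.

\begin{lemma}\label{lem:afe}
Let $f,g\in\Fc_d$. Let $s=\half+\alpha+it$, where $\alpha$ is real, $|\alpha|\le1/\Lc$ and $10^{-4}T\le t\le3T$. Put $C_t=(q_fq_g)^{1/2}(t/2\pi)^d$. Then
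\begin{multline*}
  L(s,f)\overline{L(s,g)}=\sum_{m,n\ge1}\frac{\lambda_f(m)\overline{\lambda_g(n)}}{(mn)^{\frac12+\alpha}}\Bigl(\frac nm\Bigr)^{it}\varphi\Bigl(\frac{mn}{C_t}\Bigr)\\
  +\omega\,C_t^{-2\alpha}\sum_{m,n\ge1}\frac{\lambda_g(m)\overline{\lambda_f(n)}}{(mn)^{\frac12-\alpha}}\Bigl(\frac{q_gn}{q_fm}\Bigr)^{it}\varphi\Bigl(\frac{mn}{C_t}\Bigr)+\mathcal E(t),
\end{multline*}
where $\omega$ is a constant of modulus $1$ and $\int w(t/T)|\mathcal E(t)|\dd t\ll T^\epsilon$.
\end{lemma}

\begin{proof}
Since $\Phi$ is even, the residue theorem gives
\[
  L(s,f)\overline{L(s,g)}=\sum_\pm\frac1{2\pi i}\int_{(1/\ell)}L(s\pm z,f)L(\bar s\pm z,\bar g)\,C_t^{\pm z}\,\Phi(\ell z)\frac{dz}z .
\]
For the upper sign, move the contour to the right and expand the Dirichlet series. By \eqref{eq:mellin} this gives the first sum.

For the lower sign, apply both functional equations. On $\Real z=1/\ell$,
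\[
  X_f(s-z)X_{\bar g}(\bar s-z)=\omega\,(q_g/q_f)^{it}\,C_t^{2z-2\alpha}+O\bigl((1+|z|)^4T^{-1}\bigr).
\]
For $|z|\le T^{1/3}$ this is Stirling's formula. For larger $z$ it holds because the left side and the main term are both $O(1+|z|)$. The main term gives the second sum. The error term multiplies two $L$-functions on the line $\Real s=\half-\alpha+1/\ell>\half$. Cauchy's inequality, \eqref{eq:meansquare} and the decay of $\Phi$ then give the bound for $\mathcal E$.
\end{proof}

\section{The mixed second moment}\label{sec:mixed}

For $f\in\Fc_d$ put
\[
  M_f(s)=\sum_{a\ge1}\frac{\mu_f(a)}{a^s}\,\varphi\Bigl(\frac aY\Bigr),\qquad U_f(s)=L(s,f)M_f(s).
\]
The polynomial $M_f$ has length at most $Y^2$ and first coefficient $1$. It is $O(Y^{1+\epsilon})$ for $\Real s\ge\half-1/\Lc$. Write $w_0=\int w$.

\begin{proposition}\label{prop:mixed}
There is an absolute constant $C_0$ with the following property. Let $f\ne g$ be members of $\Fc_d$, and let $s=\half+\alpha+it$. Then, for $T$ large in terms of $f$ and $g$, and uniformly for real $|\alpha|\le1/\Lc$,
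\begin{align}
  \int w(t/T)\,U_f(s)\dd t&=(w_0+o(1))T,\label{eq:first}\\
  \int w(t/T)\,U_f(s)\overline{U_g(s)}\dd t&=(w_0+o(1))T,\label{eq:cross}\\
  \int w(t/T)\,|U_f(s)|^2\dd t&\le C_0T.\label{eq:square}
\end{align}
\end{proposition}

For \eqref{eq:first}, move the line of integration to $\Real s=2$ and use the convexity bound on the horizontal segments. This gives
\[
  \int_{T_1}^{T_2}U_f(s)\dd t=T_2-T_1+O(T^{1/2+\epsilon}Y)\qquad(T_1,T_2\asymp T),
\]
and partial integration gives \eqref{eq:first}.

The proof of \eqref{eq:cross} and \eqref{eq:square} occupies the rest of the section, and we now allow $f=g$. The calculation is modelled on \cite{Young} and \cite{Bernard}. Multiply the formula of Lemma \ref{lem:afe} by $w(t/T)M_f(s)\overline{M_g(s)}$ and integrate. The term $\mathcal E$ contributes $O(T^\epsilon Y^2)$. What remains is $S_++\omega S_-$, where
\begin{equation}\label{eq:Spm}
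  S_\pm=\sum_{a,b,m,n}\frac{\mu_f(a)\lambda_{f'}(m)\overline{\mu_g(b)\lambda_{g'}(n)}}{(ab)^{\frac12+\alpha}(mn)^{\frac12\pm\alpha}}\varphi\Bigl(\frac aY\Bigr)\varphi\Bigl(\frac bY\Bigr)
  \int w_\pm(t)\Bigl(\frac{q_2bn}{q_1am}\Bigr)^{it}\varphi\Bigl(\frac{mn}{C_t}\Bigr)\dd t
\end{equation}
and the data are as follows:
\[
\begin{array}{c|c|c|c}
 &(f',g')&(q_1,q_2)&w_\pm(t)\\ \hline
S_+&(f,g)&(1,1)&w(t/T)\\
S_-&(g,f)&(q_f,q_g)&w(t/T)\,C_t^{-2\alpha}
\end{array}
\]
We call a term \emph{diagonal} if $q_1am=q_2bn$.

\subsection{The off-diagonal terms}
We use the following consequence of a theorem of Harcos \cite[Theorem 1]{Harcos}. Let $f_1,f_2$ be fixed primitive cusp forms, holomorphic or Maass, of any level and character. Let $a',b'$ be coprime positive integers, let $h\ne0$, and let $X,P\ge1$. Let $G$ be smooth and supported in $[X/4,4X]^2$, with $G^{(i,j)}\ll_{i,j}(P/X)^{i+j}$. Then, uniformly in $a'$, $b'$ and $h$,
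\begin{equation}\label{eq:harcos}
  \sum_{a'm-b'n=h}\lambda_{f_1}(m)\lambda_{f_2}(n)\,G(a'm,b'n)\ll P^2X^{9/10+\epsilon}.
\end{equation}

Fix $a,b\le Y^2$, and let $a'/b'$ be $q_1a/q_2b$ in lowest terms. Put $x=a'm$ and $h=a'm-b'n$. Insert a smooth dyadic partition in $x$, and consider the piece with $x\in[X/2,2X]$.

The $j$-th derivative of $w_\pm(t)\varphi(mn/C_t)$ is $O_j(T^{-j})$, so the integral in \eqref{eq:Spm} is negligible unless $|h|\le XT^{-1+\epsilon}$. In that case $mn\ll T^dY$ gives
\[
  X\ll T^{d/2}Y^{5/2}.
\]
If $d=1$ this forces $h=0$, so only the diagonal remains.

Let $d=2$ and fix $h\ne0$. The weight attached to $\lambda_{f'}(m)\overline{\lambda_{g'}(n)}$ is the dyadic cutoff multiplied by
\[
  \Bigl(\frac{a'b'}{x(x-h)}\Bigr)^{\frac12\pm\alpha}\int w_\pm(t)\Bigl(1-\frac hx\Bigr)^{it}\varphi\Bigl(\frac{x(x-h)}{a'b'C_t}\Bigr)\dd t .
\]
Its $j$-th derivative in $x$ is $\ll_j(ab)^{1/2}TX^{-1}(T^\epsilon/X)^j$. We insert a redundant cutoff in the variable $b'n$, apply \eqref{eq:harcos}, and sum over $h$. The result is $\ll(ab)^{1/2}X^{9/10}T^{O(\epsilon)}$. Summing over $X$, $a$ and $b$, the off-diagonal terms contribute
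\[
  \ll T^{O(\epsilon)}\,Y^4\,(TY^{5/2})^{9/10}=T^{77/80+O(\epsilon)}=o(T).
\]

\subsection{The diagonal terms}

\begin{lemma}\label{lem:Z}
For $f,g\in\Fc_d$ and $\Real z\ge1/\ell$,
\[
  \bigl|Z_{f,g}(z)/Z_{f,g}(1/\ell)\bigr|^{\pm1}\ll|\ell z|^8,
\]
with an absolute implied constant.
\end{lemma}

\begin{proof}
The logarithm of the quotient has modulus at most
\[
  4\sum_pp^{-1-1/\ell}\min(2,|z|\log p).
\]
By Mertens' estimates the primes $p\le e^{1/|z|}$ contribute $O(1)$, and the others contribute at most $8\log|\ell z|+O(1)$.
\end{proof}

By \eqref{eq:mellin}, the diagonal part of $S_\pm$ is $\int w_\pm(t)J_\pm(t)\dd t$, where
\begin{equation}\label{eq:J}
  J_\pm(t)=\frac1{(2\pi i)^3}\iiint e^{u+v}\,C_t^{z/\ell}\;\Dc_\pm\Bigl(\frac u\ell+\alpha,\frac v\ell+\alpha,\frac z\ell\pm\alpha\Bigr)\Phi(u)\Phi(v)\Phi(z)\frac{du\,dv\,dz}{uvz}.
\end{equation}
Here each variable runs over the line with real part $1$, and
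\[
  \Dc_\pm(x_1,x_2,x_3)=\sum_{q_1am=q_2bn}\frac{\mu_f(a)\lambda_{f'}(m)\overline{\mu_g(b)\lambda_{g'}(n)}}{a^{\frac12+x_1}b^{\frac12+x_2}(mn)^{\frac12+x_3}} .
\]
The series converges absolutely when every $\Real x_j>0$. This holds in \eqref{eq:J}, since $|\alpha|\le1/(100\ell)$.

The series is an Euler product. Its factor at $p\nmid q_1q_2$, and at every $p$ if $q_1=q_2$, is
\[
  1+\frac1p\Bigl(\frac{\lambda_{f'}(p)}{p^{x_3}}-\frac{\lambda_f(p)}{p^{x_1}}\Bigr)\Bigl(\frac{\overline{\lambda_{g'}(p)}}{p^{x_3}}-\frac{\overline{\lambda_g(p)}}{p^{x_2}}\Bigr)+O(p^{-2}),
\]
with an absolute implied constant. The remaining factors are bounded. Hence
\begin{equation}\label{eq:factor}
  \Dc_\pm(x_1,x_2,x_3)=H_\pm(x_1,x_2,x_3)\,\frac{Z_{f,g}(x_1+x_2)\,Z_{f',g'}(2x_3)}{Z_{f,g'}(x_1+x_3)\,Z_{f',g}(x_2+x_3)},
\end{equation}
where $H_\pm$ is continuous and bounded on the region $\Real x_j\ge0$. The bound is absolute when $q_1=q_2$. If $x_1=x_3$ then $\Dc_+=1$, because $\mu_f$ is the Dirichlet inverse of $\lambda_f$, and the quotient in \eqref{eq:factor} is also $1$. So $H_+(0,0,0)=1$.

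In \eqref{eq:J} all four arguments of the functions $Z$ have real part at least $1/\ell$. Lemma \ref{lem:Z} therefore gives
\begin{equation}\label{eq:dominate}
  |\Dc_\pm|\ll(|u|+|v|+|z|)^{32}\,\varrho_\pm,\qquad \varrho_\pm=\Bigl|\frac{Z_{f,g}Z_{f',g'}}{Z_{f,g'}Z_{f',g}}(1/\ell)\Bigr|,
\end{equation}
with an absolute implied constant when $q_1=q_2$. For large $T$, the factors $e^{u+v}C_t^{z/\ell}$ and $C_t^{-2\alpha}$ are also bounded by absolute constants.

Suppose that $f=g$. Then $q_1=q_2$ and $\varrho_\pm=1$. By \eqref{eq:dominate} and the decay of $\Phi$, both $J_\pm(t)$ are bounded by an absolute constant. This proves \eqref{eq:square}.

Suppose that $f\ne g$. The denominator of $\varrho_-$ is $Z_{f,f}Z_{g,g}$, so \eqref{eq:orth} gives $\varrho_-\ll\ell^{-2}$, and $J_-(t)=o(1)$. On the other hand $\varrho_+=1$. For fixed $u,v,z$, \eqref{eq:orth} and \eqref{eq:factor} show that the factor $\Dc_+$ in \eqref{eq:J} tends to $1$, uniformly in $\alpha$. By dominated convergence we may replace it by $1$, with an error $o(1)$ uniform in $t$ and $\alpha$. So
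\[
  J_+(t)=\varphi(1/Y)^2\,\varphi(1/C_t)+o(1)=1+o(1).
\]
This proves \eqref{eq:cross}, and completes the proof of Proposition \ref{prop:mixed}. \qed

\section{The discrete second moment}\label{sec:discrete}

\begin{proof}[Proof of Theorem \ref{thm:nonvanishing}]
Write $U_j=U_{f_j}$ and $G=\sum_{j\le r}(U_j-1)$. By \eqref{eq:first} and \eqref{eq:cross}, for $j\ne k$,
\[
  \int w(t/T)\,(U_j(s)-1)\overline{(U_k(s)-1)}\dd t=o(T).
\]
By \eqref{eq:first} and \eqref{eq:square} the same integral with $j=k$ is at most $(C_0+o(1))T$. As $r$ is fixed, for large $T$ we have
\[
  \int w(t/T)\,|G(\half+\alpha+it)|^2\dd t\le(C_0+1)\,rT\qquad(|\alpha|\le1/\Lc).
\]

The open discs of radius $1/2\Lc$ about the points $\half+it$, $t\in\Sc$, are disjoint. For an entire function $H$, the subharmonicity of $|H|^2$ therefore gives
\[
  \sum_{t\in\Sc}|H(\half+it)|^2\le\frac{4\Lc}\pi\sup_{|\alpha|\le1/\Lc}\int w(t/T)\,|H(\half+\alpha+it)|^2\dd t .
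\]
With $C_1=4(C_0+1)/\pi$ we obtain
\begin{equation}\label{eq:discrete}
  \sum_{t\in\Sc}|U_j(\half+it)|^2\le C_1T\Lc,\qquad\sum_{t\in\Sc}|G(\half+it)|^2\le C_1rT\Lc .
\end{equation}

Let $n_j$ be the number of $t\in\Sc$ with $L(\half+it,f_j)\ne0$. At the other points $U_j$ vanishes. Sum the identity $r=\sum_jU_j-G$ over $\Sc$, and apply Cauchy's inequality and \eqref{eq:discrete}. This gives
\[
  r|\Sc|\le r\bigl(C_1T\Lc\max_jn_j\bigr)^{1/2}+\bigl(C_1r|\Sc|T\Lc\bigr)^{1/2}.
\]
If $r\ge4C_1/\delta$, the last term is at most $r|\Sc|/2$. Then $\max_jn_j\ge|\Sc|^2/(4C_1T\Lc)$, and the theorem holds with $C=4C_1$.
\end{proof}

\section{Zeros of odd order}\label{sec:odd}

In this section $f$ is a primitive holomorphic cusp form of weight $k$, level $q$ and trivial character. The number of zeros of $L(s,f)$ up to height $T$ is asymptotic to $T\Lc/\pi$.

Andersen and Thorner \cite{AT} proved by Levinson's method \cite{Levinson,Conrey} that at least $6.96\%$ of these zeros lie on the critical line. We need their result in its mean value form. There are constants $R>0$ and $0<\nu<\frac14$, and a real polynomial $P$ with $P(0)=0$ and $P(1)=1$, for which the following holds. Put $\sigma_0=\half-R/\Lc$ and
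\[
  \psi(s)=\sum_{a\le T^\nu}\frac{\mu_f(a)}{a^{s+\frac12-\sigma_0}}P\Bigl(1-\frac{\log a}{\nu\Lc}\Bigr),\qquad V_Q(s)=Q\Bigl(-\frac1{2\Lc}\frac d{ds}\Bigr)L(s,f).
\]
Then for every real polynomial $Q$ with $Q(0)=1$ there is a constant $c(Q)$ with
\begin{equation}\label{eq:AT}
  \int_1^T|V_Q\psi(\sigma_0+it)|^2\dd t\sim c(Q)\,T .
\end{equation}
Moreover $Q$ can be chosen so that $Q(x)+Q(1-x)$ is a non-zero constant and
\begin{equation}\label{eq:ATnumber}
  1-\frac{\log c(Q)}{2R}\ge0.0696 .
\end{equation}

\begin{lemma}\label{lem:odd}
The function $L(s,f)$ has at least $(0.0696-o(1))T\Lc/\pi$ distinct zeros $\half+i\gamma$ of odd order with $0<\gamma\le T$.
\end{lemma}

\begin{proof}
Let $\Lambda(s)=\Gamma_f(s)L(s,f)$, where $\Gamma_f(s)$ is $(\sqrt q/2\pi)^s\Gamma(s+\frac{k-1}2)$ times a constant chosen to make $\Lambda$ real on the critical line. With $Q$ as in \eqref{eq:ATnumber}, put
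\[
  G(s)=Q\Bigl(\frac12-\frac1{2\Lc}\frac d{ds}\Bigr)\Lambda(s),\qquad V(s)=G(s)/\Gamma_f(s).
\]
The polynomial $Q(\half-x)-Q(\half)$ is odd, and the odd derivatives of $\Lambda$ are purely imaginary on the critical line. So on that line $\Real G=Q(\half)\Lambda$, where $Q(\half)\ne0$.

Fix a small $\epsilon>0$ and a large constant $b$. Choose $T_1=\epsilon T+O(1)$ and $T_2\in[T-1,T]$ which are not ordinates of zeros of $G\psi$. For $T_1\le t\le T_2$ and bounded $\sigma$ we have $\Gamma_f'/\Gamma_f=\Lc+O_\epsilon(1)$, and its derivatives are bounded. Hence
\[
  V(s)=V_Q(s)+O_\epsilon\Bigl(\sum_{j\le\deg Q}\Lc^{-j-1}|L^{(j)}(s,f)|\Bigr).
\]
Applying \eqref{eq:AT} to the polynomials $1$ and $1+x^j$ shows that $\Lc^{-j}L^{(j)}\psi$ has bounded mean square on $\Real s=\sigma_0$. Therefore
\[
  \int_{T_1}^{T_2}|V\psi(\sigma_0+it)|^2\dd t\le(c(Q)+o(1))T .
\]

On $\Real s=b$, the Dirichlet series $V_Q$ and $\psi$ have first coefficient $1$ and are close to $1$, and $V=V_Q+O_\epsilon(1/\Lc)$. So $\int_{T_1}^{T_2}\log|V\psi(b+it)|\dd t=o(T)$. On the horizontal segments the arguments of $V$ and $\psi$ are $O(\Lc)$, by the usual application of Jensen's formula.

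Let $N_G$ count, with multiplicity, the zeros of $G$ in the \emph{closed} rectangle $\mathcal R=[\half,b]\times[T_1,T_2]$. Each lies at least $R/\Lc$ to the right of $\sigma_0$. Littlewood's lemma and the concavity of the logarithm give
\begin{equation}\label{eq:NG}
  N_G\le\frac{(1-\epsilon)T\Lc}{4\pi R}\Bigl(\log\frac{c(Q)}{1-\epsilon}+o(1)\Bigr).
\end{equation}

Now replace $G$ by $G+i\eta$ with $\eta$ real, which does not change the real part. For all but finitely many $\eta$, the new function has no zeros on the left side of $\mathcal R$. If $\eta$ is small enough in terms of $T$, it has at most $N_G$ zeros in $\mathcal R$, by Hurwitz's theorem. Along the other three sides, from $\half+iT_1$ to $\half+iT_2$, its argument increases by
\[
  \Delta\arg\Gamma_f+O(\Lc)=(1-\epsilon+o(1))T\Lc .
\]
So along the critical line its argument increases by at least $(1-\epsilon+o(1))T\Lc-2\pi N_G$. Its real part $Q(\half)\Lambda$ has opposite signs at points where the argument equals consecutive multiples of $\pi$. Thus $\Lambda$ changes sign at least $(1-\epsilon+o(1))T\Lc/\pi-2N_G$ times. Insert \eqref{eq:NG}, let $\epsilon\to0$, and use \eqref{eq:ATnumber}.
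\end{proof}

\section{Simple zeros of the first factor}\label{sec:base}

\begin{proposition}\label{prop:base}
Let $F$ be $\zeta(s)$, a primitive Dirichlet $L$-function, or the $L$-function of a primitive holomorphic cusp form with trivial character. For all large $T$ there is a set of at least $10^{-7}T\Lc$ ordinates of simple zeros of $F$ on the critical line which is well spaced at height $T$.
\end{proposition}

If there were few simple zeros, a large space of test functions would be almost annihilated by the zero side of the explicit formula. We show that the prime side does not allow this.

Let $d$ be the degree of $F$, and write its non-trivial zeros as $\half+i\gamma$ with $\gamma$ complex. They are symmetric under $\gamma\mapsto\bar\gamma$. Put $T'=0.999\,T$, and let $N$ count with multiplicity the zeros with $\Real\gamma\in[T/1000,T]$. Then $N\sim dT'\Lc/2\pi$.

\subsection{The explicit formula}
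Put
\[
  \theta=1-10^{-4},\qquad I=[0,\theta\Lc],\qquad\Delta=T^{(1+\theta)/2},\qquad D=\frac{T'|I|}{2\pi}\sim\frac{\theta N}d .
\]
Fix a function $k\ge0$ of integral $1$ whose Fourier transform $\widehat k(x)=\int k(t)e^{-itx}\dd t$ is smooth and supported in $[-1,1]$. Let $W$ be the convolution of the indicator function of $[T/1000,T]$ with $\Delta^{-1}k(t/\Delta)$. Then $W$ is entire, $0\le W\le1$ on $\R$, and $\widehat W$ is supported in $[-1/\Delta,1/\Delta]$. If $|\Imag z|\le\half$ and $\Real z$ is at distance $y\ge\Delta$ from $[T/1000,T]$, then
\begin{equation}\label{eq:Wdecay}
  W(z)\ll_j(y/\Delta)^{-j}\qquad\text{for every }j.
\end{equation}

For an interval $J$, let $P_J$ be the orthogonal projection of $L^2(\R)$ onto the functions with Fourier transform supported in $J$. Let $W_\xi$ be multiplication by $W(t)e^{i\xi t}$. Write $-F'/F(s)=\sum_m\Lambda_F(m)m^{-s}$, and put
\begin{gather*}
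  b(m)=-\frac{\Lambda_F(m)}{d\Lc\sqrt m},\qquad A_0=P_IW_0P_I,\\
  A=\sum_{m\le2T^\theta}P_I\bigl(b(m)W_{-\log m}+\overline{b(m)}\,W_{\log m}\bigr)P_I .
\end{gather*}
These operators are self-adjoint, and $0\le A_0\le1$.

A function $h$ in the range of $P_I$ is entire, and $h(z)\ll T\|h\|$ for $|\Imag z|\le\half$. Apply the explicit formula \cite[Section 5.5]{IK} to $W(z)h(z)\overline{h(\bar z)}$. Only $m\le2T^\theta$ contribute, and the archimedean density is $\frac d{2\pi}\log(2+|t|)+O(1)$. We obtain
\begin{equation}\label{eq:explicit}
  \frac{2\pi}{d\Lc}\sum_\gamma W(\gamma)\,h(\gamma)\overline{h(\bar\gamma)}=\langle(A_0+A)h,h\rangle+O\bigl(\|h\|^2/\Lc\bigr).
\end{equation}
When $F=\zeta$, the polar terms are absorbed in the error by \eqref{eq:Wdecay}.

\subsection{The traces}
Let $I_1$ and $I_2$ be the two halves of $I$, and put
\[
  A_1=P_{I_1}AP_{I_1}+P_{I_2}AP_{I_2},\qquad A_2=A-A_1,\qquad\sigma^2=\frac{\theta^2}{12d^2}.
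\]
We use the normalised trace $\tau=D^{-1}\tr$, for which $\tau(A_0)=1$.

\begin{lemma}\label{lem:traces}
Up to errors $o(1)$,
\begin{gather*}
  \tau(A_0^2)=1,\qquad\tau(A^2)=4\sigma^2,\qquad\tau(A_2^2)=3\sigma^2,\\
  \tau(A_0A_1)=\tau(A_1^3)=0,\qquad\tau(A_1^2)=\tau(A_0A_1^2)=\sigma^2,\qquad\tau(A_1^4)=\tfrac{12}5\sigma^4 .
\end{gather*}
\end{lemma}

\begin{proof}
Let $J$ be $I$, $I_1$ or $I_2$, and let $2\le r\le4$. With $x_{r+1}=x_1$,
\[
  \tr\prod_{i=1}^r(P_JW_{\xi_i}P_J)=\frac1{(2\pi)^r}\int_{J^r}\prod_{i=1}^r\widehat W(x_i-x_{i+1}-\xi_i)\dd x_1\cdots dx_r .
\]
This vanishes unless every $|\xi_i|\le|J|+1/\Delta$ and $|\sum\xi_i|\le r/\Delta$.

Suppose that $\sum\xi_i=0$. Take as variables $x_1$ and the first $r-1$ arguments of $\widehat W$. The range of $x_1$ then has measure $v(\xi)+O(1/\Delta)$, where $v(\xi)$ is the measure of
\[
  \{x:\ x-\xi_1-\dots-\xi_i\in J\text{ for }0\le i<r\}.
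\]
We have $\int W^r=T'+O(\Delta)$, $\|\widehat W\|_1\ll\Lc$ and $\|\widehat W\|_2^2\ll T$. So the trace is
\begin{equation}\label{eq:trace}
  \frac{T'}{2\pi}\,v(\xi)+O(\Delta\Lc).
\end{equation}

In the traces we need, each $\xi_i$ is $0$ or $\pm\log m_i$, and either $J=I$ and $r=2$, or $J$ is a half of $I$. In both cases a non-zero term has $\prod m_i\ll T^{2\theta}$. A non-zero value of $\sum\xi_i$ is then $\gg T^{-\theta}$ in modulus, which exceeds $r/\Delta$. So only the terms with $\sum\xi_i=0$ contribute.

The terms with three or four $m_i$, all powers of one prime, have total weight $\sum\prod|b(m_i)|\ll\Lc^{-3}$. In all other terms the non-zero $\xi_i$ cancel in pairs. The simple pole of $L(s,f\times\bar f)$, or of $\zeta(s)$ if $d=1$, and Karamata's theorem give
\[
  \sum_{\log m\le x}|b(m)|^2=\frac{x^2}{2d^2\Lc^2}+o(1)\qquad(0\le x\le\Lc).
\]
So the sum over each pair $(\xi,-\xi)$ may be replaced by an integral against $|\xi|\dd\xi/(d\Lc)^2$, and the errors in \eqref{eq:trace} total $o(D)$.

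Rescale $J$ to $[0,1]$. Each pair then carries the factor $(|J|/d\Lc)^2$, which is $12\sigma^2$ for $J=I$ and $3\sigma^2$ for a half. A single pair gives the integral $\int_0^1\int_0^1|x-y|\dd x\dd y=\frac13$. This proves the assertions other than those for $A_2^2$ and $A_1^4$. Also $\tau(A_2^2)=\tau(A^2)-\tau(A_1^2)$.

For $A_1^4$ there are three pairings. The patterns $(\xi,-\xi,\xi',-\xi')$ and $(\xi,\xi',-\xi',-\xi)$ each give
\[
  \int_0^1\Bigl(\int_0^1|x-y|\dd y\Bigr)^2dx=\int_0^1(x^2-x+\half)^2\dd x=\frac7{60}.
\]
The pattern $(\xi,\xi',-\xi,-\xi')$ gives
\[
  \iint_{|\xi|+|\xi'|\le1}|\xi\xi'|\,(1-|\xi|-|\xi'|)\dd\xi\dd\xi'=\frac1{30}.
\]
The total is $\frac4{15}$, and $\frac4{15}(3\sigma^2)^2=\frac{12}5\sigma^4$.
\end{proof}

Let $\Pi_0$ be the spectral projection of $A_0$ for the eigenvalues in $[\half,1]$. Then
\begin{equation}\label{eq:Pi0}
  \tau\bigl((A_0-\Pi_0)^2\bigr)\le\tau\bigl(|A_0-\Pi_0|\bigr)\le2\tau(A_0-A_0^2)=o(1).
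\end{equation}
So $\Pi_0$ has rank $(1+o(1))D$. By Cauchy's inequality, $A_0$ may be replaced by $\Pi_0$ in Lemma \ref{lem:traces}.

\subsection{Proof of Proposition \ref{prop:base}}
Among the ordinates in $[T/1000,T]$ of simple zeros on the critical line, choose a maximal subset $\Sc$ whose points are at least $1/(100\Lc)$ apart. It is enough to show that $|\Sc|\ge N/2000$, since every hundredth point of $\Sc$ then gives the required set. Suppose instead that $|\Sc|<N/2000$.

Consider the functions $h$ in the range of $\Pi_0$ which vanish at the following points:
\begin{enumerate}
\item[(i)] every point of $\Sc$;
\item[(ii)] every real $\gamma\in[T/1000,T]$ belonging to a multiple zero;
\item[(iii)] one member of each non-real pair $\{\gamma,\bar\gamma\}$ with real part in $[T/1000,T]$;
\item[(iv)] every $\gamma$ whose real part lies outside $[T/1000,T]$ but within $(\Delta T)^{1/2}$ of it.
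\end{enumerate}
Let $\Pi$ be the orthogonal projection onto this space, and put $p=\tau(\Pi)$.

Let $N_{\mathrm{odd}}$ be the number of distinct real $\gamma\in[T/1000,T]$ of odd multiplicity. There are at most $(N-N_{\mathrm{odd}})/2$ conditions in (ii) and (iii) together, and $o(N)$ in (iv). Hence
\begin{equation}\label{eq:plower}
  p\ge1-\frac d{2\theta}\Bigl(1.001-\frac{N_{\mathrm{odd}}}N\Bigr)-o(1).
\end{equation}

Sum \eqref{eq:explicit} over an orthonormal basis of the range of $\Pi$. The zeros in (ii)--(iv), including both members of each pair, contribute nothing. The more distant zeros are negligible by \eqref{eq:Wdecay}. Each remaining $\gamma$ is real and lies within $1/(100\Lc)$ of some $\gamma'\in\Sc$. For these, Bessel's inequality gives
\[
  \sum_h|h(\gamma)|^2=\sum_h|h(\gamma)-h(\gamma')|^2\le\frac1{2\pi}\int_I|e^{i\gamma x}-e^{i\gamma'x}|^2\dd x\le10^{-4}\frac{|I|}{2\pi}.
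\]
There are at most $N$ such $\gamma$, so $\tau(\Pi(A_0+A))\le10^{-4}+o(1)$. By \eqref{eq:Pi0}, this says that
\begin{equation}\label{eq:key}
  p\le-\tau(\Pi A)+10^{-4}+o(1).
\end{equation}

Let $d=1$. Then \eqref{eq:plower} gives $p\ge0.49$. Cauchy's inequality and Lemma \ref{lem:traces} give $|\tau(\Pi A)|\le(p/3)^{1/2}+o(1)$. This contradicts \eqref{eq:key}.

Let $d=2$. There are $(0.001+o(1))T\Lc/\pi$ zeros below height $T/1000$, so Lemma \ref{lem:odd} gives $N_{\mathrm{odd}}\ge0.068N$. Then \eqref{eq:plower} gives
\[
  p\ge0.0669-o(1)>\tfrac1{15}.
\]
Conjugation by $P_{I_1}-P_{I_2}$ takes $A_2$ to $-A_2$. So the negative part of $A_2$ carries half of $\tau(A_2^2)$, and Cauchy's inequality gives
\[
  -\tau(\Pi A_2)\le\sigma(3p/2)^{1/2}+o(1).
\]
Put $X=-A_1/\sigma$ and $a=\tau(\Pi X)/p$. Since $\sigma^{-1}\ge\sqrt{48}$, dividing \eqref{eq:key} by $p\sigma$ gives
\[
  a\ge(1-0.0015)\sqrt{48}-\sqrt{22.5}-o(1)>2.17,\qquad\text{so}\qquad a^2>4.7 .
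\]

By Lemma \ref{lem:traces}, the operators $\Pi_0$, $X$ and $X^2-\Pi_0$ are asymptotically orthogonal for the inner product defined by $\tau$. Their squared norms tend to $1$, $1$ and $\frac75$. Their inner products with $\Pi$ are $p$, $pa$ and at least $p(a^2-1)$, the last because $\tau(\Pi X)^2\le p\,\tau(\Pi X^2)$. Bessel's inequality now gives
\[
  p=\tau(\Pi^2)\ge p^2\Bigl(1+a^2+\tfrac57(a^2-1)^2\Bigr)-o(1)\ge15.4\,p^2-o(1).
\]
This contradicts $p>\frac1{15}$, and the proposition follows. \qed

\section{Elliptic curves, number fields and products}\label{sec:applications}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $f$ and $f_K$ be the newforms of weight two attached to $E$ and to its quadratic twist by $K$ \cite{BCDT}. They have trivial character, and
\[
  L(s,E/K)=L(s,f)L(s,f_K).
\]
A newform of weight two has at most one non-trivial self-twist, so the map $K\mapsto f_K$ is at most two-to-one.

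Put $\delta=10^{-7}$, $r=\lceil C/\delta\rceil$, $B=2r$ and $c=\delta^2/C$. Fix a finite set of quadratic fields. Let $T$ be large enough for Theorem \ref{thm:nonvanishing} to apply to every choice of $r$ distinct forms $f_K$ from this set. Let $\Sc$ be the set given by Proposition \ref{prop:base} for $L(s,f)$.

If $t\in\Sc$ and $L(\half+it,f_K)\ne0$, then $\half+it$ is a simple zero of $L(s,E/K)$. Suppose that more than $B$ of the fields had $N^*(T,L(\cdot,E/K))<cT\Lc$. They would supply $r$ distinct forms contradicting Theorem \ref{thm:nonvanishing}. This proves the second assertion. Applying it to an arbitrary set of $B+1$ fields gives the first.
\end{proof}

For the other theorems we iterate. Call a function $F$ \emph{$\delta$-rich} if, for arbitrarily large $T$, there is a set of at least $\delta T\Lc$ ordinates of simple zeros of $F$ on the critical line which is well spaced at height $T$. Such a function has $\limsup N^*(T,F)/T\Lc\ge\delta$.

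\begin{lemma}\label{lem:step}
Let $F$ be $\delta$-rich, let $d\in\{1,2\}$ and let $e\ge1$ be an integer. Then $F(s)L(s,f)^e$ is $(\delta^2/C)$-rich for all but at most $C/\delta$ members $f$ of $\Fc_d$.
\end{lemma}

\begin{proof}
Take any $r=\lceil C/\delta\rceil$ distinct members of $\Fc_d$. Apply Theorem \ref{thm:nonvanishing} to the sets of simple zeros of $F$, along a sequence of heights tending to infinity. Some index $j$ occurs at infinitely many of these heights, and then $F(s)L(s,f_j)^e$ is $(\delta^2/C)$-rich. So there are fewer than $r$ exceptions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fields}]
In each case the normal closure of $K$ has Galois group $S_3$ or the dihedral group of order eight. This group has a unique irreducible representation of dimension two. It is faithful, and it is induced from a character of a subgroup of index two. By the theorems of Hecke and Maass, its Artin $L$-function is $L(s,f_K)$ for some $f_K\in\Fc_2$. The form is holomorphic of weight one if the representation is odd, and is a Maass form if it is even. Decomposing the permutation representation gives
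\[
  \zeta_K(s)=\begin{cases}\zeta(s)L(s,f_K)&\text{if $K$ is cubic},\\ \zeta_k(s)L(s,f_K)&\text{if $K$ is quartic},\\ \zeta_k(s)L(s,f_K)^2&\text{if $K$ is sextic}.\end{cases}
\]
By faithfulness, $f_K$ determines the normal closure. Within each family, with $k$ fixed, it therefore determines $K$ up to isomorphism.

Proposition \ref{prop:base} shows that $\zeta(s)$ is $10^{-7}$-rich, so Lemma \ref{lem:step} with $d=2$ gives (a). With $d=1$, the lemma shows that $\zeta_k(s)=\zeta(s)L(s,\chi_k)$ is $(10^{-14}/C)$-rich for all but at most $10^7C$ quadratic fields $k$. A further application with $d=2$ gives (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:products}]
Put $\delta_1=10^{-7}$ and $\delta_{j+1}=\delta_j^2/C$. By Proposition \ref{prop:base}, $F$ is $\delta_1$-rich. Suppose that the product of the first $j$ factors is $\delta_j$-rich. By Lemma \ref{lem:step}, the product of the first $j+1$ is $\delta_{j+1}$-rich for all but at most $2C/\delta_j$ choices of $f_{j+1}$. The theorem follows with $B_n=2C/\delta_{n-1}$ and $c_n=\delta_n$.
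\end{proof}

\begin{thebibliography}{99}

\bibitem{AF} L. Alp\"oge and R. Furman, \emph{More than two thirds of the zeta zeros are simple and on the critical line}, arXiv:2608.13637.

\bibitem{AT} N. Andersen and J. Thorner, \emph{Zeros of $\mathrm{GL}_2$ $L$-functions on the critical line}, Forum Math. 33 (2021), 477--491.

\bibitem{Bernard} D. Bernard, \emph{Modular case of Levinson's theorem}, Acta Arith. 167 (2015), 201--237.

\bibitem{BH} E. Bombieri and D. A. Hejhal, \emph{On the distribution of zeros of linear combinations of Euler products}, Duke Math. J. 80 (1995), 821--862.

\bibitem{BP} E. Bombieri and A. Perelli, \emph{Distinct zeros of $L$-functions}, Acta Arith. 83 (1998), 271--281.

\bibitem{Booker} A. R. Booker, \emph{Simple zeros of degree 2 $L$-functions}, J. Eur. Math. Soc. 18 (2016), 813--823.

\bibitem{BMN} A. R. Booker, M. B. Milinovich and N. Ng, \emph{Quantitative estimates for simple zeros of $L$-functions}, Mathematika 65 (2019), 375--399.

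\bibitem{BCDT} C. Breuil, B. Conrad, F. Diamond and R. Taylor, \emph{On the modularity of elliptic curves over $\Q$: wild $3$-adic exercises}, J. Amer. Math. Soc. 14 (2001), 843--939.

\bibitem{Conrey} J. B. Conrey, \emph{More than two fifths of the zeros of the Riemann zeta function are on the critical line}, J. Reine Angew. Math. 399 (1989), 1--26.

\bibitem{CG} J. B. Conrey and A. Ghosh, \emph{Simple zeros of the Ramanujan $\tau$-Dirichlet series}, Invent. Math. 94 (1988), 403--419.

\bibitem{CGG} J. B. Conrey, A. Ghosh and S. M. Gonek, \emph{Simple zeros of the zeta function of a quadratic number field. I}, Invent. Math. 86 (1986), 563--576.

\bibitem{deFaveri} A. de Faveri, \emph{Simple zeros of $\mathrm{GL}(2)$ $L$-functions}, arXiv:2109.15311.

\bibitem{GLL} F. Gon\c calves, D. de Laat and N. Leijenhorst, \emph{Multiplicity of nontrivial zeros of primitive $L$-functions via higher-level correlations}, preprint (2023).

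\bibitem{Harcos} G. Harcos, \emph{An additive problem in the Fourier coefficients of cusp forms}, Math. Ann. 326 (2003), 347--365.

\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc. Colloq. Publ. 53, 2004.

\bibitem{Lamzouri} Y. Lamzouri, \emph{A new proof that more than $2/3$ of the zeros of the Riemann zeta function are simple and on the critical line}, arXiv:2609.02882.

\bibitem{Levinson} N. Levinson, \emph{More than one third of zeros of Riemann's zeta-function are on $\sigma=1/2$}, Adv. Math. 13 (1974), 383--436.

\bibitem{LR} X. Li and M. Radziwi\l\l, \emph{The Riemann zeta function on vertical arithmetic progressions}, Int. Math. Res. Not. (2015), 325--354.

\bibitem{MN} M. B. Milinovich and N. Ng, \emph{Simple zeros of modular $L$-functions}, Proc. London Math. Soc. 109 (2014), 1465--1506.

\bibitem{Montgomery} H. L. Montgomery, \emph{The pair correlation of zeros of the zeta function}, Proc. Sympos. Pure Math. 24 (1973), 181--193.

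\bibitem{PC} A. Pearce-Crump, \emph{The sixth moment of a degree two $L$-function of arbitrary level}, arXiv:2609.39706.

\bibitem{Young} M. P. Young, \emph{A short proof of Levinson's theorem}, Arch. Math. 95 (2010), 539--548.

\end{thebibliography}

\end{document}
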